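\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\BC}{\geq_{\mathrm{BC}}0}

\begin{document}

\title[Bott-Chern nonnegative cotangent bundles]{Bott-Chern nonnegative cotangent bundles and the complex Hopf conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32Q55, 53C55, 57R20, 32Q05.}
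\keywords{Bott-Chern nonnegativity, cotangent bundle, Chern number, Euler number, complex Hopf conjecture, geodesic flow.}

\begin{abstract}
We prove that if the cotangent bundle of a compact complex manifold is nonnegative in the sense of Bott and Chern, then its signed Chern numbers are either all positive or all zero. They are positive exactly when the canonical bundle is ample. For this class of manifolds, in every dimension, this settles the complex Hopf conjecture of Li and Zheng and the simultaneous positivity question of Li. No holomorphic one-forms and no assumption on the fundamental group are needed. In the K\"ahler case we also show that a monomial in the Chern classes is nonzero exactly when its degree is at most the Kodaira dimension. The proof reads the curvature as the covariance of a random symmetric matrix. When the Euler form vanishes, the kernels of this matrix define a measure invariant under the geodesic flow.
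\end{abstract}

\maketitle

\section{Introduction}
All manifolds in this article are connected, and $n$ denotes the complex dimension.

Bott and Chern (\cite{BC}) singled out a class of Hermitian holomorphic vector bundles with nonnegative Chern forms, which contains all globally generated bundles. Li (\cite{Li1}) proved that the Chern numbers of such a bundle $E$ on a compact complex manifold satisfy
$$0\leq c_n[E]\leq c_\lambda[E]\leq c_1^n[E].$$
This leaves open whether the smallest of them can vanish when the largest does not. For a general bundle it can (Example \ref{exbundle}). For the cotangent bundle, where $c_n[E]$ is the signed Euler number, this is expected to be impossible. Building on Smyth's work \cite{Sm}, Li confirmed the expectation for manifolds immersed in complex tori (\cite[Thm 7.3]{Li1}). Li and Zheng then proposed a complex analogue of the Hopf conjecture (\cite[\S 4]{LZ}).

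\begin{conjecture}[Li-Zheng]\label{conj}
A compact K\"ahler manifold $M$ with nonpositive holomorphic bisectional curvature and quasi-negative Ricci curvature satisfies $(-1)^nc_n[M]>0$.
\end{conjecture}

More generally, Li (\cite{Li2}) asked for \emph{simultaneous positivity}: if the cotangent bundle of a compact complex or K\"ahler manifold is semipositive in one of the usual senses, are its signed Chern numbers either all positive or all zero?

Besides submanifolds of tori, Conjecture \ref{conj} is known for surfaces (\cite{LZ}) and for K\"ahler hyperbolic manifolds (\cite{Gr}). The theorems of Cao-Xavier and Jost-Zuo on nonpositive sectional curvature (\cite{CX}, \cite{JZ}) give only the weak inequality. The known routes to strict positivity in higher dimensions use either holomorphic one-forms (\cite{Sm}, \cite{Zh}, \cite{PS}) or $L^2$-cohomology on an infinite covering (\cite{Gr}). We use only the curvature condition of Bott and Chern.

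This article has two purposes. \emph{The first} is to describe the geometry forced by a vanishing Euler form. The curvature of a Bott-Chern nonnegative cotangent bundle is the covariance of a Gaussian random bilinear form $A$ on the tangent space, and the Euler form is the expectation of $|\det A|^2$. If the metric is K\"ahler and this expectation vanishes identically, we show that the kernels of $A$ define a measure invariant under the geodesic flow (Proposition \ref{propinv}). Consequently a smooth family of complete flat complex lines passes through an open set (Theorem \ref{thmlines}). The metric need not be real analytic, and its curvature need not have constant rank.

\emph{The second purpose} is to apply this to Chern numbers. \emph{The first application} (Theorem \ref{thmmain}) is our main result: \emph{on any compact complex manifold with Bott-Chern nonnegative cotangent bundle, the signed Chern numbers are all positive if the canonical bundle is ample, and all zero otherwise.} \emph{The second application} (Theorem \ref{thmclasses}) determines in the K\"ahler case which Chern monomials of lower degree are nonzero.

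The model for our argument is classical. On a submanifold of Euclidean space, $A$ is the second fundamental form in a random normal direction. It is always singular precisely when the dual variety is degenerate, and then the contact loci are linear (see \cite{GH}). Theorem \ref{thmlines} is an intrinsic version of this fact, with no ambient space. Flat leaves also appear in the work of Wu-Zheng and Liu (\cite{WZ}, \cite{Liu}), where they integrate the kernel of the Ricci form. Here the kernel depends on $A$, and the Ricci form may well be definite (Example \ref{exlocal}). The main tools are Price's formula for Gaussian expectations (\cite{Pr}) and a variant of Piola's identity for cofactors.

We do not prove Conjecture \ref{conj} for arbitrary metrics of nonpositive bisectional curvature. Our argument starts from the pointwise nonnegativity of the Euler form. For Griffiths positive bundles this holds up to rank three (\cite{Wa}) but fails in general (\cite{Du}).

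\subsection*{Organization of this article}
Section \ref{secpre} fixes notation and records the results we quote. Section \ref{secmain} contains the technical results, and Section \ref{secex} gives examples. The two applications occupy Sections \ref{secapp1} and \ref{secapp2}. Proposition \ref{propinv} is proved in Section \ref{secproof}.

\section{Preliminaries}\label{secpre}
Let $g$ be a Hermitian metric on the holomorphic tangent bundle $T$ of $M$, and $h$ the dual metric on $T^*$. Let $e_1,\dots,e_n$ be a local unitary frame of $T$ with dual frame $\theta^1,\dots,\theta^n$, and put $\omega=\sqrt{-1}\sum\theta^i\wedge\overline{\theta^i}$. Denote by $\nabla$ the Chern connection of $T$ and by $\Theta$ its curvature, and set
$$Q_{pi\bar q\bar j}:=-\langle\Theta(e_p,\overline{e_q})e_i,e_j\rangle .$$
The curvature matrix of $(T^*,h)$ is then $\Omega^i_j=\sum_{p,q}Q_{pi\bar q\bar j}\,\theta^p\wedge\overline{\theta^q}$.

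\begin{definition}[Bott-Chern]
The metric $h$ is \emph{Bott-Chern nonnegative}, written $h\BC$, if at every point $\Omega=\Lambda\wedge\overline{\Lambda^t}$ for some matrix $\Lambda$ of $(1,0)$-forms.
\end{definition}

Equivalently, the Hermitian matrix $Q$, with rows $(p,i)$ and columns $(q,j)$, is positive semidefinite. This is dual Nakano semipositivity of $T^*$ (cf. \cite{Fi}), and it implies that $g$ has nonpositive bisectional curvature. The factorization is often required on a neighborhood of each point, but only the pointwise condition is used here and in the proof of Theorem \ref{thmLi}.

Suppose $h\BC$. At each $x\in M$ there is a centered complex Gaussian random bilinear form $A$ on $T_x$, with entries $A_{pi}=A(e_p,e_i)$, such that
\begin{equation}\label{cov}
\E_x[A_{pi}\overline{A_{qj}}]=Q_{pi\bar q\bar j},\qquad \E_x[A_{pi}A_{qj}]=0.
\end{equation}
The support of its law is a linear space $\cA_x$, namely the range of $Q(x)$. Let $\rho_j(A)$ be the sum of the squared absolute values of the $j\times j$ minors of $A$. It does not depend on the unitary frame.

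\begin{lemma}\label{lemchern}
The form $c_j(T^*,h)\wedge\omega^{n-j}$ is a positive constant times $\E_x[\rho_j]\,\omega^n$. Moreover, $c_j(T^*,h)$ vanishes at $x$ if and only if every element of $\cA_x$ has rank less than $j$.
\end{lemma}

\begin{proof}
Put $a_i=\sum_pA_{pi}\theta^p$, so that $\Omega^i_l=\E_x[a_i\wedge\overline{a_l}]$. For $I=\{i_1<\dots<i_j\}$ put $a_I=a_{i_1}\wedge\dots\wedge a_{i_j}$. Since the $a_i$ anticommute, Wick's formula gives $\E_x[a_I\wedge\overline{a_I}]=(-1)^{j(j-1)/2}\det(\Omega^i_l)_{i,l\in I}$. Hence
$$c_j(T^*,h)=\frac{(\sqrt{-1})^{j^2}}{(2\pi)^j}\sum_{|I|=j}\E_x[a_I\wedge\overline{a_I}].$$
The coefficients of the $a_I$ are the $j\times j$ minors of $A$, and both claims follow.
\end{proof}

We shall differentiate Gaussian expectations whose covariance changes rank. Let $S$ be a finite-dimensional complex vector space. For $C\in S$ write $\partial_CF(A)$ and $\bar\partial_CF(A)$ for the derivatives $\partial/\partial z$ and $\partial/\partial\bar z$ of $F(A+zC)$ at $z=0$. Call a smooth function $F(x,A)$ \emph{tame} if each of its derivatives is bounded by a polynomial in $|A|$, locally uniformly in $x$.

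\begin{lemma}[Price's formula]\label{lemprice}
Let $Q(x)=\E_x[A\otimes\overline A]\in S\otimes\overline S$ be a smooth family of positive semidefinite covariances, and let $F$ be tame. Then $x\mapsto\E_x[F]$ is of class $C^1$. If $v$ is a complex tangent vector and $v(Q)=\sum_\beta C^\beta\otimes\overline{\varepsilon_\beta}$, then
$$v\big(\E_x[F]\big)=\E_x\Big[v(F)+\sum_\beta\partial_{C^\beta}\bar\partial_{\varepsilon_\beta}F\Big].$$
\end{lemma}

\begin{proof}
If $Q$ is positive definite, the Gaussian density $\gamma$ satisfies the heat equation $v(\gamma)=\sum_\beta\partial_{C^\beta}\bar\partial_{\varepsilon_\beta}\gamma$, and we integrate by parts twice. In general apply this to $Q+\epsilon I$. The corresponding random vector is $(Q+\epsilon I)^{1/2}W$ with $W$ a standard Gaussian vector. So the expectation of any tame function converges locally uniformly in $x$ as $\epsilon\to0$, and the formula passes to the limit.
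\end{proof}

We quote three known results. For a partition $\lambda$ of $j$, write $c_\lambda=\prod_ic_{\lambda_i}$. For real $(j,j)$-forms, $\alpha\leq\beta$ means that $\beta-\alpha$ is at each point a sum of forms $(\sqrt{-1})^{j^2}\psi\wedge\overline\psi$ with $\psi$ of type $(j,0)$.

\begin{theorem}[{Li, \cite[Thm 3.2]{Li1}}]\label{thmLi}
If $h\BC$ and $\lambda$ is a partition of $j\leq n$, then
$$0\leq c_j(T^*,h)\leq c_\lambda(T^*,h)\leq c_1(T^*,h)^j.$$
\end{theorem}

\begin{theorem}[{Siu, Demailly, Moishezon; see \cite[Ch. 2]{MM}}]\label{thmSiu}
Let $L$ be a Hermitian line bundle with semipositive curvature on a compact complex manifold $M$, and suppose $c_1^n[L]>0$. Then $L$ is big, and there is a bimeromorphic holomorphic map from a projective manifold onto $M$. If $M$ is also K\"ahler, then it is projective.
\end{theorem}

\begin{theorem}[{Liu, \cite{Liu}}]\label{thmLiu}
Let $M$ be a compact K\"ahler manifold with nonpositive bisectional curvature, and let $r$ be the maximal rank of its Ricci form. Then $r$ is the Kodaira dimension $\kappa(M)$. A finite \'etale cover of $M$ is a flat torus bundle over a compact K\"ahler manifold $N$ of dimension $r$ with $K_N$ ample, and its metric is locally the product of the metric of $N$ with a flat metric.
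\end{theorem}

\section{Main technical results}\label{secmain}
We begin with a $\partial\bar\partial$-Bochner argument which shows that the metric is often automatically K\"ahler.

\begin{lemma}\label{lemkahler}
Suppose that $M$ is compact, that $h\BC$, and that there is a bimeromorphic holomorphic map $p:M'\to M$ with $M'$ compact K\"ahler. Then $g$ is a K\"ahler metric.
\end{lemma}

\begin{proof}
We may assume $n\geq2$. The identity of $T$ is a holomorphic $T$-valued one-form $\alpha$, and $\omega=\sqrt{-1}\{\alpha,\alpha\}$, where $\{\cdot,\cdot\}$ combines the wedge product with $g$. The torsion is the $(2,0)$-form $\tau=\nabla\alpha=\sum\tau^i\otimes e_i$, and $\bar\partial\tau=\Theta\wedge\alpha$. Therefore $\partial\omega=\sqrt{-1}\{\tau,\alpha\}$ and
$$\sqrt{-1}\,\partial\bar\partial\omega=\{\tau,\tau\}+\{\Theta\wedge\alpha,\alpha\}=\sum_i\tau^i\wedge\overline{\tau^i}+\E_x[a\wedge\overline a],$$
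where $a=\sum A_{qi}\,\theta^q\wedge\theta^i$. Pull this back to $M'$, multiply by the $(n-2)$-th power of a K\"ahler form, and integrate. The left side gives zero by Stokes' theorem, and each term on the right is pointwise nonnegative. Thus the $p^*\tau^i$ vanish, and so $\tau=0$.
\end{proof}

For the rest of this section $(M,g)$ is compact K\"ahler and $h\BC$. The tensor $Q_{pi\bar q\bar j}$ is then symmetric in $p,i$, so the elements of $\cA_x$ are symmetric forms. Put
$$m:=\max\{\operatorname{rank}A\ :\ A\in\cA_x,\ x\in M\},\qquad\rho:=\rho_m.$$
By Lemma \ref{lemchern}, $m$ is the largest degree in which the Chern form is not identically zero.

Let $\pi:SM\to M$ be the bundle of unit vectors in $T$. Let $\cX$ be the complex vector field on $SM$ whose value at $u$ is the horizontal lift of $u$, and put
$$X_1=\cX+\overline{\cX},\qquad X_2=\sqrt{-1}\,(\cX-\overline{\cX}).$$
These are the horizontal lifts of the real vectors $u+\bar u$ and $J(u+\bar u)$. In particular $X_1$ generates the geodesic flow.

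For a nonzero subspace $K\subset T_x$, let $\Av_K$ denote the mean over the unit sphere of $K$. If $m<n$, define a finite positive measure $\mu$ on $SM$ by
\begin{equation}\label{defmu}
\int\psi\,d\mu:=\int_M\E_x\big[\rho(A)\,\Av_{\ker A}\psi\big]\,\omega^n.
\end{equation}
The expression in brackets is zero when $\operatorname{rank}A<m$, and it is continuous on the set of forms of rank at most $m$.

\begin{proposition}\label{propinv}
If $1\leq m<n$, then $\int\cX\psi\,d\mu=0$ for every smooth function $\psi$ on $SM$. Hence $\mu$ is invariant under the flows of $X_1$ and $X_2$.
\end{proposition}

The proof is given in Section \ref{secproof}. We now deduce its geometric consequence.

\begin{theorem}\label{thmlines}
If $1\leq m<n$, there are a nonempty open set $U\subset M$, a constant $C$, and a smooth map $f:U\times\C\to M$ with the following properties.
\begin{enumerate}
\item $f(x,0)=x$ for all $x\in U$.
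\item Each $f_x:=f(x,\cdot)$ is holomorphic, and $f_x^*\omega=\sqrt{-1}\,dz\wedge d\bar z$.
\item The differential of $f(\cdot,z)$ has norm at most $Ce^{C|z|}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mathcal Z$ be the support of $\mu$, and let $\Phi^1_s,\Phi^2_t$ be the flows of $X_1,X_2$. By Proposition \ref{propinv} both flows preserve $\mathcal Z$.

The set $\mathcal Z$ is the closure of the set of unit vectors $u\in\ker A$, where $A\in\cA_x$ has rank $m$ and $x\in M$. Indeed, that closure clearly carries $\mu$. Conversely, let $\psi\geq0$ be continuous and positive at such a vector $u$. Then the integrand in \eqref{defmu} is continuous on $M$, and it is positive at $x$ because the Gaussian has full support in $\cA_x$.

Take such $A$ and $u$, and any $A'\in\cA_x$. Choose a complement of $\ker A$, on which $A$ is nondegenerate. On the span of this complement and $u$, the determinant of $A+zA'$ equals $czA'(u,u)+O(z^2)$ with $c\neq0$. It vanishes identically by the definition of $m$, so $A'(u,u)=0$. By \eqref{cov},
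$$\langle\Theta(u,\bar u)u,e_j\rangle=-\E_x\big[A'(u,u)\overline{A'(u,e_j)}\big]=0,$$
where $A'$ now denotes the random form. By continuity $\Theta(u,\bar u)u=0$ for all $u\in\mathcal Z$.

As $\nabla$ is torsion free, $[X_1,X_2]$ is vertical, and its value at $u$ is a constant multiple of $\Theta(u,\bar u)u$. So this bracket vanishes along every orbit of $\Phi^1$ in $\mathcal Z$. It follows that
\begin{equation}\label{commute}
d\Phi^1_s\big(X_2(u)\big)=X_2\big(\Phi^1_su\big),\qquad u\in\mathcal Z.
\end{equation}

The set where $\E_x[\rho]>0$ is open and nonempty. Choose a point of it at which $\dim\cA_x$ is as large as possible. Near this point $Q$ has constant rank, so the $\cA_x$ form a smooth vector bundle. On a small neighborhood $U$ we can therefore choose a smooth section $A(x)$ of rank $m$ and a smooth unit vector field $u(x)\in\ker A(x)$ with bounded differential. Then $u(x)\in\mathcal Z$. Define
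$$f(x,s+\sqrt{-1}\,t):=\pi\big(\Phi^1_s\Phi^2_t\,u(x)\big).$$
Property (1) is clear. Put $v=\Phi^1_s\Phi^2_t\,u(x)$. Then $\partial_sf=v+\bar v$, and \eqref{commute} gives $\partial_tf=J(v+\bar v)$. This proves (2). Property (3) is Gronwall's inequality for smooth flows on the compact manifold $SM$.
\end{proof}

\section{Examples}\label{secex}
The first two examples show that the hypothesis of our main theorem goes well beyond global generation.

\begin{example}
Bott-Chern nonnegativity passes to direct sums, pull-backs and holomorphic quotient bundles (cf. \cite[Ex. 4.1]{Li1}). So $T^*$ has such a metric whenever it is a quotient of a direct sum of semipositive line bundles and unitary flat bundles. The class of manifolds with $h\BC$ is also closed under products and under passing to immersed submanifolds.
\end{example}

\begin{example}
On a compact quotient of the complex ball, $Q_{pi\bar q\bar j}$ is a positive multiple of $\delta_{pq}\delta_{ij}+\delta_{pj}\delta_{iq}$, so $h\BC$. Such a manifold may have no holomorphic one-forms at all, as fake projective planes show (\cite{Mu}). By the previous example, $h\BC$ on every manifold immersed in a product of ball quotients and tori.
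\end{example}

The next two examples show that both the special nature of $T^*$ and compactness are needed.

\begin{example}\label{exbundle}
The bundle $\Omega^1_{\mathbb P^3}(2)$ is globally generated. Its total Chern class is $(1+H)^4/(1+2H)=1+2H+2H^2$. Hence $c_1^3=8$ and $c_3=0$.
\end{example}

\begin{example}\label{exlocal}
Give the closed submanifold $\{(x_1,x_2,y,x_1y,x_2y)\}$ of $\C^5$ its induced metric. By the Gauss equation $h\BC$, and $\cA_x$ consists of the Hessians of the linear functions on $\C^5$ that are critical at $x$. In the coordinates $(x_1,x_2,y)$ these are
$$\begin{pmatrix}0&0&a\\0&0&b\\a&b&0\end{pmatrix},\qquad a,b\in\C.$$
They are all singular but have no common kernel. So the Euler form vanishes identically while the Ricci form is negative definite. In particular no pointwise argument can prove Theorem \ref{thmmain}.
\end{example}

\section{The first application}\label{secapp1}
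The family of lines in Theorem \ref{thmlines} spreads at most exponentially. On a manifold of general type it would have to spread faster.

\begin{lemma}\label{lemgrowth}
Let $M$ be a projective manifold with a K\"ahler form $\omega$. If there is a map $f$ as in Theorem \ref{thmlines}, then $K_M$ is not big.
\end{lemma}

\begin{proof}
Suppose $K_M$ is big. Let $H$ be an ample line bundle with a metric whose curvature satisfies $\sqrt{-1}\,\Theta_H\geq c\,\omega$, where $c>0$. By Kodaira's lemma there is a nonzero section $\sigma$ of $K_M^{\otimes\ell}\otimes H^{-1}$ for some $\ell\geq1$. Pick $x\in U$ with $\sigma(x)\neq0$, and real tangent vectors $w_1,\dots,w_n$ at $x$ whose $(1,0)$-parts form a basis of $T_x$.

Let $J_i(z)\in T_{f(x,z)}$ be the $(1,0)$-part of the derivative of $f(\cdot,z)$ along $w_i$. Differentiating the equation $\partial f/\partial\bar z=0$ in local holomorphic coordinates shows that $J_i$ is a holomorphic section of $f_x^*T$. Hence
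$$\xi:=(f_x^*\sigma)\cdot(J_1\wedge\dots\wedge J_n)^{\otimes\ell}$$
is a holomorphic section of $f_x^*H^{-1}$. By (1) we have $\xi(0)\neq0$. By (3) we have $\log|\xi(z)|^2\leq C'(1+|z|)$ for some constant $C'$.

By (2) and the Poincar\'e-Lelong formula, $\log|\xi|^2-c|z|^2$ is subharmonic on $\C$. It is finite at $0$ and tends to $-\infty$ as $|z|\to\infty$. This contradicts the maximum principle.
\end{proof}

\begin{theorem}\label{thmmain}
Let $M$ be a compact complex manifold whose cotangent bundle carries a Bott-Chern nonnegative Hermitian metric. Then exactly one of the following holds.
\begin{enumerate}
\item $M$ is projective, $K_M$ is ample, and $(-1)^nc_\lambda[M]>0$ for every partition $\lambda$ of $n$.
\item All Chern numbers of $M$ vanish.
\end{enumerate}
In the first case the metric is necessarily K\"ahler.
\end{theorem}

\begin{proof}
The Chern numbers of $T^*$ are the signed Chern numbers of $M$. If $c_1^n[T^*]=0$, then (2) holds by Theorem \ref{thmLi}.

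Otherwise $c_1^n[T^*]>0$. The curvature of $K_M=\det T^*$ is semipositive, so Theorem \ref{thmSiu} shows that $K_M$ is big and that $M$ has a projective modification. By Lemma \ref{lemkahler} the metric $g$ is K\"ahler, and hence $M$ is projective. The Ricci form has rank $n$ somewhere, so $K_M$ is ample by Theorem \ref{thmLiu}.

Suppose that $c_n[T^*]=0$. The nonnegative form $c_n(T^*,h)$ then vanishes identically, while $c_1(T^*,h)$ does not. By Lemma \ref{lemchern} we have $1\leq m<n$. Theorem \ref{thmlines} and Lemma \ref{lemgrowth} now say that $K_M$ is not big, which is a contradiction.

Thus $c_n[T^*]>0$, and Theorem \ref{thmLi} gives $c_\lambda[T^*]\geq c_n[T^*]>0$ for all $\lambda$.
\end{proof}

For a K\"ahler metric, $-Q$ is the curvature viewed as a Hermitian form on $\operatorname{Sym}^2T$. Nonpositive bisectional curvature means that this form is nonpositive on products $v\cdot w$.

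\begin{corollary}
Conjecture \ref{conj} holds in every dimension for K\"ahler metrics whose curvature is nonpositive on all of $\operatorname{Sym}^2T$.
\end{corollary}

\begin{proof}
The hypothesis says that $h\BC$. Quasi-negativity of the Ricci curvature gives $(-1)^nc_1^n[M]>0$, which excludes case (2) of Theorem \ref{thmmain}.
\end{proof}

\section{The second application}\label{secapp2}
On a K\"ahler manifold, simultaneous positivity holds in each degree separately.

\begin{theorem}\label{thmclasses}
Let $M$ be a compact complex manifold admitting a K\"ahler metric, and let $h$ be any Bott-Chern nonnegative metric on $T^*$. Then its dual $g$ is K\"ahler, and for each partition $\lambda$ of $j\leq n$ the following hold.
\begin{enumerate}
\item If $j\leq\kappa(M)$, then $\int_Mc_\lambda(T^*,h)\wedge\omega^{n-j}>0$.
\item If $j>\kappa(M)$, then the form $c_\lambda(T^*,h)$ vanishes identically.
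\end{enumerate}
In particular $c_\lambda(M)\neq0$ in $H^{2j}(M;\mathbb R)$ if and only if $j\leq\kappa(M)$.
\end{theorem}

\begin{proof}
The metric $g$ is K\"ahler by Lemma \ref{lemkahler}, so Theorem \ref{thmLiu} applies. Put $r=\kappa(M)$. If $j>r$, then $c_1(T^*,h)^j=0$, and (2) follows from Theorem \ref{thmLi}.

Suppose $1\leq j\leq r$, and let $N$ be as in Theorem \ref{thmLiu}. Locally $M$ is the product of $N$ and a flat factor. So the metric on the cotangent bundle of $N$ is Bott-Chern nonnegative, and the spaces $\cA_x$ of $M$ are those of $N$, extended by zero. Since $K_N$ is ample, Theorem \ref{thmmain} gives $c_r[N]\neq0$. By Lemma \ref{lemchern}, some $\cA_x$ contains a form of rank $r$, and therefore $\int_Mc_j(T^*,h)\wedge\omega^{n-j}>0$. Theorem \ref{thmLi} now gives (1).
\end{proof}

The following characterizations extend several of those in \cite[Thm 7.3]{Li1} beyond submanifolds of tori.

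\begin{corollary}
For a compact K\"ahler manifold $M$ with Bott-Chern nonnegative cotangent bundle, the following are equivalent.
\begin{enumerate}
\item $K_M$ is ample.
\item $M$ is of general type.
\item All signed Chern numbers of $M$ are positive.
\item The Euler number of $M$ is nonzero.
\item No finite \'etale cover of $M$ is a fiber bundle whose fiber is a torus of positive dimension.
\end{enumerate}
\end{corollary}

\begin{proof}
The implications $(1)\Rightarrow(2)$ and $(3)\Rightarrow(4)$ are clear, and $(2)\Rightarrow(3)$ is Theorem \ref{thmclasses} with $j=n$. Multiplicativity of the Euler number gives $(4)\Rightarrow(5)$. Finally $(5)\Rightarrow(1)$ follows from Lemma \ref{lemkahler} and Theorem \ref{thmLiu}.
\end{proof}

\section{Proof of Proposition \ref{propinv}}\label{secproof}
Fix a smooth complex-valued function $\psi$ on $SM$. Fix also a smooth function $\chi:\mathbb R\to[0,1]$ that is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For $\delta>0$ define a vector field of type $(1,0)$ on $M$ by
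\begin{equation}\label{defY}
Y_\delta(x):=\E_x\Big[\rho\,\chi(\rho/\delta)\,\Av_{\ker A}\big(\psi(u)\,u\big)\Big].
\end{equation}
Write $\dv Y=\sum_a\langle\nabla_{e_a}Y,e_a\rangle$. We shall prove that $Y_\delta$ is of class $C^1$ and that
\begin{equation}\label{goal}
\Big|\dv Y_\delta(x)-\E_x\big[\rho\,\chi(\rho/\delta)\Av_{\ker A}(\cX\psi)\big]\Big|
\leq C\,\E_x\big[(1+|A|)^\ell\,\mathbf 1_{\{\delta\leq\rho\leq2\delta\}}\big],
\end{equation}
with $C$ and $\ell$ independent of $x$ and $\delta$.

This suffices. On a compact K\"ahler manifold $\int_M\dv Y_\delta\,\omega^n=0$. For each $A$, the indicator function in \eqref{goal} vanishes once $\delta$ is small. So integrating \eqref{goal} and letting $\delta\to0$ gives $\int\cX\psi\,d\mu=0$ by dominated convergence. Taking conjugates, the same holds for $\overline\cX$, and hence for $X_1$ and $X_2$. Applying this to $\psi\circ\Phi^i_s$ shows that $\int\psi\circ\Phi^i_s\,d\mu$ does not depend on $s$.

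\medskip\noindent\emph{Step 1. The Bianchi identity.}
Fix $x_0\in M$ and a local unitary frame with $\nabla e_i=0$ at $x_0$. Use it to identify the nearby tangent spaces with $\C^n$, so that the $\cA_x$ lie in the space $S$ of symmetric $n\times n$ matrices. Let $\{\varepsilon_\beta\}$ be the standard basis of $S$.

By the second Bianchi identity, $\nabla_aQ_{pi\bar q\bar j}$ is symmetric in $a,p,i$. Thus at $x_0$
\begin{equation}\label{bianchi}
e_a(Q)=\sum_\beta B^\beta_a\otimes\overline{\varepsilon_\beta},
\end{equation}
where each $B^\beta$ is a \emph{symmetric trilinear form} on $\C^n$. For any such form $B$ we write $B_v=B(v,\cdot,\cdot)\in S$ and $B_a=B_{e_a}$. The $B^\beta$ are bounded independently of $x_0$ and of the frame.

\medskip\noindent\emph{Step 2. Two algebraic identities.}
Let $I\subset\{1,\dots,n\}$ have $m$ elements. The indices $i,j$ will run over $I$, and $y,y'$ over its complement. For $A\in S$ put $P=(A_{ij})$ and $\Delta=\det P$. Where $\Delta\neq0$, define vectors
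$$v_y=e_y+\sum_iZ_{iy}e_i\quad\text{by}\quad A(e_j,v_y)=0\ \text{ for all }j,$$
and put $\varphi_{yy'}=A(v_y,v_{y'})$. The functions $Z_{iy}$ and $\varphi_{yy'}$ are holomorphic in $A$.

If $\Delta\neq0$, then $A$ has rank $m$ exactly when all $\varphi_{yy'}$ vanish. In that case the $v_y$ form a basis of $\ker A$, and $Z$ is the usual affine coordinate of $\ker A$ in the $I$-th chart of the Grassmannian. The Cauchy-Binet formula then gives
$$\rho=|\Delta|^2w(Z),\qquad w(Z):=\det(1+ZZ^*)^2.$$
Conversely, if $A$ has rank $m$ and $\ker A$ lies in the $I$-th chart, then $\Delta\neq0$.

Differentiating the definitions in a direction $D\in S$ gives, on all of $\{\Delta\neq0\}$,
\begin{equation}\label{derivs}
\begin{aligned}
\partial_D\Delta&=\Delta\sum_{i,j}(P^{-1})_{ij}D(e_i,e_j),\\
\partial_DZ_{iy}&=-\sum_j(P^{-1})_{ij}D(e_j,v_y),\\
\partial_D\varphi_{yy'}&=D(v_y,v_{y'}).
\end{aligned}
\end{equation}
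Let $B$ be a symmetric trilinear form, and let $v_y^a$ be the components of $v_y$. Then \eqref{derivs} and the symmetry of $B$ yield
\begin{equation}\label{piola}
\sum_a\partial_{B_a}(\Delta\,v_y^a)=\partial_{B_{v_y}}\Delta+\Delta\sum_i\partial_{B_i}Z_{iy}=0
\end{equation}
and
\begin{equation}\label{contact}
\partial_{B_{v_y}}Z_{iy'}=-\sum_j(P^{-1})_{ij}B(v_y,e_j,v_{y'})=-\sum_j(P^{-1})_{ij}\,\partial_{B_j}\varphi_{yy'}.
\end{equation}

\medskip\noindent\emph{Step 3. Extending the integrand to all of $S$.}
Fix a partition of unity $\{\eta_I\}$ on the Grassmannian of $(n-m)$-planes in $\C^n$, with $\eta_I$ compactly supported in the $I$-th chart. If $K$ is the plane with coordinate $Z$ in that chart, then $\Av_K(\psi(u)u)$ lies in $K$. So we can write
$$\eta_I(K)\,w(Z)\Av_K\big(\psi(u)\,u\big)=\sum_yb^y(x,Z)\,v_y.$$
The functions $b^y$ are smooth and supported in a fixed compact set of values of $Z$. They and their first derivatives in $Z$ are bounded independently of $x_0$ and of the frame. On $\{\Delta\neq0\}$ put
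$$t=\frac{|\Delta|^2w(Z)}{\delta},\qquad\Gamma^y=\overline\Delta\,\chi(t)\,b^y(x,Z),\qquad F_I=\Delta\sum_y\Gamma^yv_y.$$
On the support of $\Gamma^y$, the matrix $Z$ is bounded and $|\Delta|$ is bounded away from zero. Hence $F_I$ extends by zero to a tame function on $S$.

On matrices of rank at most $m$, the sum $\sum_IF_I$ is the expression in brackets in \eqref{defY}. So Lemma \ref{lemprice} shows that $Y_\delta$ is $C^1$. At $x_0$, derivatives in our frame are covariant derivatives. Lemma \ref{lemprice} and \eqref{bianchi} therefore give
\begin{equation}\label{divY}
\begin{aligned}
\dv Y_\delta(x_0)={}&\E_{x_0}\big[\rho\,\chi(\rho/\delta)\Av_{\ker A}(\cX\psi)\big]\\
&+\sum_I\sum_\beta\E_{x_0}\Big[\bar\partial_{\varepsilon_\beta}\sum_a\partial_{B^\beta_a}F_I^a\Big].
\end{aligned}
\end{equation}
It remains to estimate the last line for each $I$. From now on $x=x_0$ in $b^y$.

\medskip\noindent\emph{Step 4. Using the bound on the rank.}
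Let $G$ be a tame function on $S$, independent of $x$, on whose support $Z$ is bounded and $|\Delta|$ is bounded away from zero. Let $\varphi$ be one of the $\varphi_{yy'}$. Then $\varphi G$ is tame. Since every element of every $\cA_x$ has rank at most $m$, we have $\E_x[\varphi G]=0$ for \emph{all} $x$ near $x_0$.

Differentiate this along $e_a$ by Lemma \ref{lemprice}. As $\varphi$ is holomorphic,
$$\partial_D\bar\partial_\varepsilon(\varphi G)=\bar\partial_\varepsilon(G\,\partial_D\varphi)+\varphi\,\partial_D\bar\partial_\varepsilon G,$$
and the last term vanishes on $\cA_{x_0}$. We obtain, for each $a$,
\begin{equation}\label{null}
\sum_\beta\E_{x_0}\Big[\bar\partial_{\varepsilon_\beta}\big(G\,\partial_{B^\beta_a}\varphi\big)\Big]=0.
\end{equation}

\medskip\noindent\emph{Step 5. The estimate.}
Regard $\Gamma^y$ as a smooth function of $\Delta$ and $Z$, both of which are holomorphic in $A$. For a symmetric trilinear form $B$, apply \eqref{piola}, then the chain rule and \eqref{contact}. This gives
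$$\sum_a\partial_{B_a}F_I^a=\Delta\sum_y\partial_{B_{v_y}}\Gamma^y=\sum_{j,y,y'}G^{jyy'}\,\partial_{B_j}\varphi_{yy'}+\mathcal R(B),$$
where
$$G^{jyy'}=-\Delta\sum_i(P^{-1})_{ij}\frac{\partial\Gamma^y}{\partial Z_{iy'}},\qquad
\mathcal R(B)=\overline\Delta\;t\chi'(t)\sum_yb^y\,\partial_{B_{v_y}}\Delta.$$
The functions $G^{jyy'}$ do not depend on $B$ and satisfy the assumptions of Step 4. By \eqref{null} they contribute nothing to \eqref{divY}. So the $I$-th term in the last line of \eqref{divY} equals
$$\sum_\beta\E_{x_0}\big[\bar\partial_{\varepsilon_\beta}\mathcal R(B^\beta)\big].$$

The function $\mathcal R(B)$ is supported where $1\leq t\leq2$ and $Z$ lies in a fixed compact set. The entries of $\Delta P^{-1}$ are polynomials in $A$. So by \eqref{derivs}, each of
$$\partial_{B^\beta_{v_y}}\Delta,\qquad\bar\partial_{\varepsilon_\beta}\overline\Delta,\qquad\overline\Delta\,\bar\partial_{\varepsilon_\beta}\overline Z$$
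is bounded on this support by a polynomial in $|A|$, independently of $\delta$ and $x_0$. The first of these is holomorphic, so $\bar\partial_{\varepsilon_\beta}$ annihilates it. The same kind of bound then holds for $\overline\Delta\,\bar\partial_{\varepsilon_\beta}b^y$ and for
$$\overline\Delta\,\bar\partial_{\varepsilon_\beta}t=t\big(\bar\partial_{\varepsilon_\beta}\overline\Delta+\overline\Delta\,\bar\partial_{\varepsilon_\beta}\log w\big).$$
By the product rule,
$$\big|\bar\partial_{\varepsilon_\beta}\mathcal R(B^\beta)\big|\leq C(1+|A|)^\ell\,\mathbf 1_{\{1\leq t\leq2\}},$$
with $C$ and $\ell$ independent of $\delta$ and $x_0$. On $\cA_{x_0}\cap\{\Delta\neq0\}$ we have $t=\rho/\delta$. This proves \eqref{goal}, and with it Proposition \ref{propinv}. \qed

\end{document}
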